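\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\f}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\mathcal{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{On the number of sets missed by a union of intersecting families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s asked in 1973 how many $k$-element subsets of an $n$-element set can be covered by $r$ intersecting families. Write $n=2k+d$. Lov\'asz's theorem on Kneser graphs says that some set is missed whenever $r\le d+1$. We prove that, for all such $n$, $k$ and $r \geq 2$, the smallest possible proportion of missed sets is
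\[
\Theta\big(\min\{1,\ d/\sqrt{rn}\}\big)^{r-1},
\]
with absolute implied constants. This gives the order of magnitude of the number of missed sets for each fixed $r$ and all $n$ and $k$, including the range $d=o(\sqrt n)$, where unions of stars are far from optimal. For $r=2$ and $d=o(\sqrt n)$ we show that the proportion is $(1+o(1))\,d\sqrt{2/(\pi n)}$, so that a 1986 construction of Frankl and F\"uredi is asymptotically optimal. We also prove a conjecture of Kiselev and Kupavskii, that the number of missed sets is always at least exponential in $k$. Our main tool is a waist inequality for the discrete cube, which we prove using Morse theory.
\end{abstract}

\maketitle

\section{Introduction}

We write $[n]=\{1,\ldots,n\}$, and $\binom{[n]}{k}$ for the collection of its $k$-element subsets. A family of sets is \emph{intersecting} if no two of its members are disjoint. The basic example is a \emph{star}, which consists of all the sets containing a given point. By the Erd\H{o}s--Ko--Rado theorem \cite{EKR}, no intersecting subfamily of $\binom{[n]}{k}$ is larger than a star when $n\ge 2k$.

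In 1973, Erd\H{o}s \cite{erdos} asked for the largest size of a union of $r$ intersecting subfamilies of $\binom{[n]}{k}$. It is convenient to count the sets that are left over, so we define
\[
u(n,k,r):=\min\left\{1-\frac{|\f_1\cup\ldots\cup\f_r|}{\binom nk}:\ \f_1,\ldots,\f_r\subset\binom{[n]}{k}\text{ intersecting}\right\}.
\]
Equivalently, $u(n,k,r)$ is the least proportion of the vertices of the Kneser graph $KG(n,k)$ whose deletion leaves an $r$-colourable graph. Throughout the paper, $d:=n-2k\geq 0$. Lov\'asz's solution \cite{lovasz} of Kneser's conjecture tells us when any sets are left over at all.

\begin{thm}[Lov\'asz, 1978]\label{thm:lovasz}
We have $u(n,k,r)>0$ if and only if $r\le d+1$.
\end{thm}

Erd\H{o}s conjectured that in this range it is best to use $r$ stars. Frankl and F\"uredi \cite{ff} confirmed this for $r=2$ and $n>\frac12(3+\sqrt5)k$, and Inozemtsev and Kupavskii \cite{ik} did so for large $n$ satisfying $n>(2+\epsilon)k^2+r$. For fixed $r$, Ellis and Lifshitz \cite{el} came much closer to $n=2k$.

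\begin{thm}[Ellis, Lifshitz, 2019]\label{thm:el}
For each $r\ge2$ there is $C(r)>0$ such that $u(n,k,r)=\binom{n-r}{k}/\binom nk$ whenever $d\ge C(r)k^{2/3}$.
\end{thm}

They conjectured that $k^{2/3}$ can be replaced by $\sqrt k$. For smaller $d$, the problem has a different character. Frankl and F\"uredi \cite{ff} split $[n]$ into two halves, and took the two families of sets that contain a majority of one of the halves. When $d=o(\sqrt n)$, these families miss only a proportion $o(1)$ of the $k$-sets, whereas two stars miss about a quarter. The same can be done with $r$ blocks $X_1,\ldots,X_r$ of nearly equal size, by taking
\begin{equation}\label{eq:majority}
\f_i=\Big\{A\in\binom{[n]}{k}:\ |A\cap X_i|>|X_i|/2\Big\}\qquad(i\in[r]).
\end{equation}

Much less has been known about lower bounds on $u(n,k,r)$ in this range. One difficulty is that a positive lower bound valid up to $r=d+1$ contains Theorem \ref{thm:lovasz}. Kiselev and Kupavskii \cite[Section 2]{kk}, who restated Erd\H{o}s's problem, observed that one can average over copies of Schrijver's subgraph \cite{schrijver} of $KG(n,k)$. For fixed $d$ and $r=d+1$, this gives a lower bound of order $n^{-d}$, while (\ref{eq:majority}) gives an upper bound of order $n^{-d/2}$.

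Our main result determines $u(n,k,r)^{1/(r-1)}$ up to an absolute constant factor, for every triple $(n,k,r)$ with $r\geq 2$.

\begin{thm}\label{thm:main}
Let $k\ge1$ and $r\ge2$, let $n=2k+d$ with $d\ge r-1$, and put $\beta:=\min\{1,d/\sqrt{rn}\}$. Then
\[
(10^{-6}\beta)^{r-1}\le u(n,k,r)\le(150\beta)^{r-1}.
\]
\end{thm}

In particular, for each fixed $r$ we have
\[
u(n,k,r)=\Theta_r\big((d/\sqrt n)^{r-1}\big)\qquad\text{for all }r-1\le d\le\sqrt n,
\]
and the families (\ref{eq:majority}) are optimal up to a constant factor. For example, to lower the chromatic number of $KG(2k+d,k)$ by one, where $d \geq 1$ is fixed, it is necessary and sufficient to delete a proportion $\Theta_d(k^{-d/2})$ of its vertices. Our proof does not use Theorem \ref{thm:lovasz}.

For two families, we can also find the leading constant.

\begin{thm}\label{thm:two}
If $n\to\infty$ and $1\le d=o(\sqrt n)$, then
\[
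u(n,k,2)=(1+o(1))\sqrt{\frac2\pi}\cdot\frac d{\sqrt n}.
\]
\end{thm}

The upper bound here comes from the construction of Frankl and F\"uredi. The case $d=1$ says that a largest induced bipartite subgraph of the odd graph $KG(2k+1,k)$ omits a proportion $(1+o(1))/\sqrt{\pi k}$ of the vertices.

When $r$ is large compared with $k$, an error factor exponential in $r$ is too coarse, and one would like a bound in terms of $k$ alone. Kiselev and Kupavskii \cite[Conjecture 1]{kk} conjectured that $n-2k+1$ intersecting families always miss at least $c^k$ sets, for an absolute constant $c>1$. A short separate argument proves this for large $k$, with any $c<2$.

\begin{thm}\label{thm:exp}
Let $k\ge2$ and $n\ge2k$. Any union of at most $n-2k+1$ intersecting subfamilies of $\binom{[n]}{k}$ misses at least
\[
\frac1k\binom{2k-2}{k-1}^{1/2}=(2-o(1))^k
\]
members of $\binom{[n]}{k}$.
\end{thm}

We remark that when $n\ge3k-2$, one can miss as few as $3^{k-1}$ sets: use (\ref{eq:majority}) with $k-1$ blocks of size three and $n-3k+2$ blocks of size one, leaving one point unused (see \cite{ik,kk}). Kiselev and Kupavskii believe that $3$ is the correct base, and we do not settle this. Nor do we determine the extremal families, or the leading constant in Theorem \ref{thm:main} for $r\ge3$. It seems likely that majorities on $r$ nearly equal blocks of odd size are asymptotically optimal whenever $r$ is fixed and $d=o(\sqrt n)$.

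\subsection*{Our proof techniques}
For $a\in[-1,1]^n$, let $\mu_a$ be the product measure on $\{-1,1\}^n$ with mean $a$, and let
\[
V(a):=\sum_{j=1}^n(1-a_j^2)
\]
be its total variance. Thus $\mu:=\mu_0$ is the uniform measure, and $V(a)$ is small when $\mu_a$ has little randomness left. Theorem \ref{thm:main} rests on the following quantitative form of the Borsuk--Ulam theorem.

\begin{thm}\label{thm:waist}
Let $1\le m<n$ and $0<\eta<1$. Let $\Omega$ be the set of points of $[-1,1]^n$ with at most $m$ coordinates equal to zero, and let $F:\Omega\to\R^m$ be continuous and odd. Then the set
\[
Z:=\{a\in\Omega:\ F(a)=0,\ V(a)\le m+\eta(n-m)\}
\]
is nonempty, and every $\h\subset\{-1,1\}^n$ with $\h=-\h$ satisfies
\[
\mu(\h)\ge\eta^{m/2}\inf_{a\in Z}\mu_a(\h).
\]
\end{thm}

To illustrate this, let $G:\{-1,1\}^n\to\R^m$ be odd, and suppose that changing one coordinate moves $G$ by Euclidean distance at most $1$. Let $\sqrt m\le t<\sqrt n$, and take $F(a)=\E_{\mu_a}G$ and $\eta=t^2/n$. For $a\in Z$, the Efron--Stein inequality gives $\E_{\mu_a}\|G\|^2\le V(a)/4\le t^2/2$. By Markov's inequality and Theorem \ref{thm:waist},
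\[
\mu(\|G\|\le t)\ge\tfrac12\,(t/\sqrt n)^m.
\]
Sums over $m$ equal blocks show that this is sharp up to a factor $O(1)^m$.

Theorem \ref{thm:waist} is a discrete relative of Gromov's waist inequality \cite{gromov}; see \cite{ahk} for continuous results on odd maps. The idea of shrinking a measure while keeping its centre on a fibre of the map appears in the work of Klartag \cite{klartag}, who did this for Gaussian measures and holomorphic maps by stochastic localization. Our maps have no regularity, and we use Morse theory instead. We show that a suitable perturbation of $a\mapsto\log\mu_a(\h)$ has more than $m$ descending directions at each of its critical points. A small symmetric $m$-sphere around the origin can therefore be pushed out towards the vertices of the cube with little gain in $\mu_a(\h)$, and the Borsuk--Ulam theorem finds a zero of $F$ on the way.

For Theorem \ref{thm:main}, we extend the $r$ families to maximal intersecting families of subsets of $[n]$. We then choose $F$ so that, at a zero $a$, all of these have the same $\mu_a$-measure, and $\mu_a$ is centred on the middle layer. If $d$ is large compared with $r$, Kleitman's correlation argument \cite{kleitman} shows that $\mu_a$ gives substantial weight to the missed sets near the middle layer. If $d$ is comparable to $r$, we first round $a$ to a face of dimension at most $r$, and then argue in the spirit of Matou\v{s}ek's proof \cite{matousek} of Theorem \ref{thm:lovasz}. Theorem \ref{thm:two} is proved by compressions and a Gaussian inequality, and Theorem \ref{thm:exp} by finding interlacing pairs in the shadow of the family of missed sets.

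\section{Definitions, notation and tools}

\subsection*{Definitions and notation}
Logarithms are natural. We identify $A\subset[n]$ with the point $x\in\{-1,1\}^n$ that has $x_j=1$ exactly when $j\in A$, so that $-x$ is the complement of $x$. For $a\in\R^n$ we put $S(a):=\sum_ja_j$. The $k$-sets are then the points $x$ with $S(x)=-d$, and $S(x)\equiv d\pmod 2$ for all $x\in\{-1,1\}^n$. A function on $\{-1,1\}^n$ or $\R^n$ is \emph{increasing} if it is non-decreasing in each coordinate.

The \emph{density} of $\A\subset\binom{[n]}{\ell}$ is $\sigma(\A):=|\A|/\binom n\ell$. The \emph{upper shadow} $\partial^+\A$ consists of the $(\ell+1)$-sets that contain a member of $\A$, and the \emph{lower shadow} $\partial^-\A$ consists of the $(\ell-1)$-sets contained in a member of $\A$. We write
\[
\Delta(\A):=\sigma(\partial^+\A)-\sigma(\A).
\]

For distinct $i,j\in[n]$, the \emph{compression} $C_{ij}$ replaces $j$ by $i$ in each member of $\A$ that contains $j$ but not $i$, unless the resulting set is already in $\A$. We call $\A$ \emph{left-compressed} if it is fixed by all $C_{ij}$ with $i<j$, and \emph{right-compressed} if it is fixed by all $C_{ij}$ with $i>j$.

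\subsection*{Tools}
The local LYM inequality states that $\Delta(\A)\ge0$. Hence the density of a down-set in $\binom{[n]}{\ell}$ is a non-increasing function of $\ell$. Compressions preserve $|\A|$ and do not increase $|\partial^+\A|$. A maximal intersecting family of subsets of $[n]$ is an up-set containing exactly one set from each complementary pair. See \cite{bollobas} for these facts.

We use the following standard estimates. For $n\geq 1$ and $0\leq j\leq n$ we have $\binom nj\le2^n/\sqrt n$. For $1\le k\le n/2$,
\begin{equation}\label{eq:binom}
\binom nk\ge\frac{2^{nH_2(k/n)}}{\sqrt{2n}}\ge\frac{2^{n-d^2/n}}{\sqrt{2n}},
\end{equation}
where $H_2(p)\ge4p(1-p)$ is the binary entropy function. If $S(a)=0$, then Bernstein's inequality (see \cite{blm}) gives
\begin{equation}\label{eq:bernstein}
\mu_a(|S|>d)\le2\exp\Big(-\frac{d^2}{2V(a)+4d/3}\Big).
\end{equation}

\begin{lem}[Harris \cite{harris}]\label{lem:harris}
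If $\D_1,\ldots,\D_r\subset\{-1,1\}^n$ are down-sets and $a\in[-1,1]^n$, then $\mu_a(\bigcap_i\D_i)\ge\prod_i\mu_a(\D_i)$.
\end{lem}

We use the Borsuk--Ulam theorem in the following form (see \cite[\S4]{deimling}).

\begin{thm}[Borsuk]\label{thm:borsuk}
Let $O\subset\R^{m+1}$ be a bounded open set with $0\in O=-O$. Then every continuous odd map from the boundary of $O$ to $\R^m$ has a zero.
\end{thm}

The next lemma is a standard consequence of Morse theory.

\begin{lem}\label{lem:morse}
Let $X$ be a smooth manifold without boundary, and let $\Psi:X\to(-\infty,t^*)$ be smooth and proper. Suppose that the Hessian of $\Psi$ has at least $m+1$ negative eigenvalues at every critical point. Then for each $t_0<t^*$, every continuous map from a finite $m$-dimensional complex to $X$ is homotopic to a map into $\{\Psi\le t_0\}$.
\end{lem}
\begin{proof}
By Sard's theorem, we may decrease $t_0$ to a regular value, and choose a regular value $t_1\in(t_0,t^*)$ such that the image of the map lies in $\{\Psi<t_1\}$. The set $\Psi^{-1}[t_0,t_1]$ is compact. By a $C^2$-small perturbation supported in its interior, we can make all the critical points in this set nondegenerate. By compactness, they all have index at least $m+1$ if the perturbation is small enough. So, up to a homotopy equivalence fixing $\{\Psi\le t_0\}$, the set $\{\Psi\le t_1\}$ is obtained from $\{\Psi\le t_0\}$ by attaching finitely many cells of dimension at least $m+1$ \cite[\S3]{milnor}. A map from an $m$-dimensional complex can be pushed off all of these cells.
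\end{proof}

Finally, we need a Gaussian inequality, which follows from the rotation argument of Maurey and Pisier \cite{pisier}.

\begin{lem}\label{lem:gauss}
Let $M\ge3$, and let $Y=(Y_1,\ldots,Y_{M-1})$ be a standard Brownian bridge sampled at the times $1/M,\ldots,(M-1)/M$. If $\phi:\R^{M-1}\to[0,1]$ is increasing, then
\[
M\,\E[\phi(Y)(Y_1+Y_{M-1})]\ge\sqrt{32/\pi}\ \Var\,\phi(Y).
\]
\end{lem}
\begin{proof}
By mollifying, we may assume that $\phi$ is smooth with bounded gradient. Let $Y'$ be an independent copy of $Y$. For each $\theta$, the pair consisting of $Y\cos\theta+Y'\sin\theta$ and its derivative in $\theta$ has the same law as $(Y,Y')$. Integrating over $0\le\theta\le\pi/2$ gives
\[
2\Var\,\phi(Y)\le\E|\phi(Y)-\phi(Y')|\le\frac\pi2\,\E|\langle\nabla\phi(Y),Y'\rangle|\le\sqrt{\frac\pi8}\sum_i\E\,\partial_i\phi(Y).
\]
The last step uses $\partial_i\phi\ge0$ and $\E|Y_i'|\le1/\sqrt{2\pi}$, which holds since $\Var\,Y_i'\le1/4$. The density of $Y$ is proportional to $\exp(-\frac M2\sum_{i=1}^M(y_i-y_{i-1})^2)$, where $y_0=y_M=0$. So integration by parts gives $\sum_i\E\,\partial_i\phi(Y)=M\,\E[\phi(Y)(Y_1+Y_{M-1})]$.
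\end{proof}

\section{Proofs of the main results}

We begin with Theorem \ref{thm:waist}. Given $w:\{-1,1\}^n\to(0,\infty)$ and a real number $0<s<n$, define
\begin{equation}\label{eq:potential}
\begin{split}
P(a)&:=\E_{\mu_a}w=\sum_xw(x)\prod_{j=1}^n\frac{1+a_jx_j}2,\\
\Phi(a)&:=\log P(a)+\frac s2\log(V(a)-s).
\end{split}
\end{equation}
The polynomial $P$ is positive on $[-1,1]^n$, so $\Phi$ is smooth near every point of the cube at which $V>s$. The key computation is the following.

\begin{lem}\label{lem:index}
Let $a\in[-1,1]^n$ with $V(a)>s$, and let $J=\{j:|a_j|<1\}$. If $\partial_j\Phi(a)=0$ for all $j\in J$, then the matrix $(\partial_i\partial_j\Phi(a))_{i,j\in J}$ has at least $s$ negative eigenvalues.
\end{lem}
\begin{proof}
All indices below range over $J$. Put
\[
v_j:=1-a_j^2,\qquad\kappa:=\frac s{V(a)-s},\qquad\xi_j(x):=\frac{x_j}{1+a_jx_j}=\frac{x_j-a_j}{v_j}.
\]
On the support of $\mu_a$ we have $\partial_j\log\mu_a(x)=\xi_j(x)$ and $\partial_j\xi_j=-\xi_j^2$. Let $\nu$ be the probability measure $\nu(x)=w(x)\mu_a(x)/P(a)$. Let $C$ be the covariance matrix of $(\xi_j)$ under $\nu$, and let $e_j:=\E_\nu\xi_j^2$. Then
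\[
\partial_j\log P=\E_\nu\xi_j,\qquad\partial_i\partial_j\log P=C_{ij}-\delta_{ij}e_j.
\]
The function $\frac s2\log(V-s)$ has first derivatives $-\kappa a_j$ and second derivatives $-\kappa\delta_{ij}-2\kappa a_ia_j/(V(a)-s)$. Hence, as quadratic forms,
\begin{equation}\label{eq:hessian}
(\partial_i\partial_j\Phi(a))\le C-\Lambda,\qquad\text{where }\Lambda:=\mathrm{diag}(e_j+\kappa).
\end{equation}

By hypothesis, $\E_\nu\xi_j=\kappa a_j$. Since $x_j^2=1$, we have the identity $v_j\xi_j^2=1-2a_j\xi_j$. Therefore
\[
v_je_j=1-2\kappa a_j^2\le1.
\]
The matrix $Q:=\Lambda^{-1/2}C\Lambda^{-1/2}$ is positive semidefinite, so at most $\mathrm{tr}\,Q$ of its eigenvalues are $1$ or more. As $C_{jj}\le e_j$, the number of its eigenvalues that are less than $1$ is at least
\[
|J|-\mathrm{tr}\,Q\ge\sum_{j}\frac\kappa{e_j+\kappa}\ge\sum_{j}\frac{\kappa v_j}{1+\kappa v_j}\ge\frac\kappa{1+\kappa}V(a)=s.
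\]
Thus $C-\Lambda$ is negative definite on a subspace of dimension at least $s$, and the lemma follows from (\ref{eq:hessian}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waist}.]
Let $N:=m+\eta(n-m)$. Fix $\epsilon>0$ and real numbers $s,N'$ with $m<s<N'<N$, and define $P$ and $\Phi$ by (\ref{eq:potential}) with $w=1_\h+\epsilon$. Both functions are even, because $\h=-\h$. We will find $a\in Z$ with
\begin{equation}\label{eq:goal}
\mu_a(\h)+\epsilon\le(\mu(\h)+\epsilon)\Big(\frac{n-s}{N'-s}\Big)^{s/2}.
\end{equation}
The theorem then follows on letting $\epsilon\to0$, $s\to m$ and $N'\to N$.

To avoid the boundary of the cube, we work on the torus $(\R/2\pi\mathbb Z)^n$, with $a(\theta):=(\sin\theta_1,\ldots,\sin\theta_n)$. We write $V(\theta)$ for $V(a(\theta))$. On the open set $\{V(\theta)>s\}$, let $\Psi(\theta):=\Phi(a(\theta))$. Suppose that $\theta$ is a critical point of $\Psi$, and let $J=\{j:\cos\theta_j\ne0\}$. Then $\partial_j\Phi(a(\theta))=0$ for $j\in J$, and so
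\[
\partial_i\partial_j\Psi(\theta)=\cos\theta_i\cos\theta_j\,\partial_i\partial_j\Phi(a(\theta))\qquad(i,j\in J).
\]
Since $s>m$, Lemma \ref{lem:index} shows that the Hessian of $\Psi$ has at least $m+1$ negative eigenvalues at every critical point.

Let
\[
X:=\{\theta:\ V(\theta)>s,\ \Psi(\theta)<\Psi(0)\}.
\]
The fixed points of $\theta\mapsto-\theta$ all have $a(\theta)=0$, so none of them lies in $X$. Hence $X\to\bar X:=X/\pm$ is a double cover of smooth manifolds. The function $\Psi$ descends to $\bar X$. It is proper as a map to $(-\infty,\Psi(0))$, since $\Psi\to-\infty$ as $V\to s$.

As $\Psi$ is even, $\theta=0$ is a critical point. A small sphere in an $(m+1)$-dimensional subspace on which the Hessian at $0$ is negative definite gives an odd map $S^m\to X$, with $V>N$ on its image. This descends to a map $\mathbb{RP}^m\to\bar X$. Since $P\ge\epsilon$, there is $t_0<\Psi(0)$ such that $V<N'$ wherever $\Psi\le t_0$. By Lemma \ref{lem:morse}, our map extends to a homotopy $\mathbb{RP}^m\times[0,1]\to\bar X$ with $V>N$ at time $0$ and $V<N'$ at time $1$.

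For each $I\subset[n]$ with $|I|=m+1$, the equations $\sin\theta_j=0$ $(j\in I)$ define a closed submanifold of $\bar X$ of codimension $m+1$. After a small perturbation, which preserves the two strict inequalities above, the homotopy is smooth and transverse to each of these submanifolds. Its domain is compact and has dimension $m+1$, so only finitely many points are mapped into them.

Now lift the homotopy to $X$, and identify $S^m\times[0,1]$ with the shell $T=\{y\in\R^{m+1}:1\le\|y\|\le2\}$. We obtain a continuous odd map $H:T\to X$ with the following properties:
\begin{itemize}
\item $V(H(y))>N$ when $\|y\|=1$, and $V(H(y))<N'$ when $\|y\|=2$;
\item $a(H(y))\in\Omega$ for all but finitely many $y\in T$.
\end{itemize}
Choose $N''\in(N',N)$ different from the values of $V\circ H$ at the exceptional points, and let
\[
O:=\{y:\|y\|\le1\}\cup\{y\in T:\ V(H(y))>N''\}.
\]
This is a bounded symmetric open neighbourhood of $0$, and $V\circ H=N''$ on its boundary. So $y\mapsto F(a(H(y)))$ is a well-defined continuous odd map on the boundary of $O$. By Theorem \ref{thm:borsuk}, it has a zero $y$.

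The point $a=a(H(y))$ lies in $Z$. Since $H(y)\in X$, we have $\Phi(a)<\Phi(0)$. As $V(a)=N''>N'$ and $V(0)=n$, this gives (\ref{eq:goal}).
\end{proof}

\subsection*{The order of magnitude}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}.]
Let $\f_1,\ldots,\f_r\subset\binom{[n]}{k}$ be intersecting, and suppose that their union has density $1-u$. Extend each $\f_i$ to a maximal intersecting family of subsets of $[n]$. Let $f_i:\{-1,1\}^n\to\{-1,1\}$ take the value $1$ exactly on this family, so that $f_i$ is odd and increasing. Define
\[
\D:=\{x:\ f_i(x)=-1\text{ for all }i\},\qquad\e:=\{x\in\D:\ -d\le S(x)\le4d\},
\]
and let $\h:=\e\cup(-\e)$.

The down-set $\D$ has density at most $u$ in $\binom{[n]}{k}$, and hence in every higher layer. The family $\e$ is contained in at most $5d/2+1\le4d$ of these layers, and each layer has uniform measure at most $1/\sqrt n$. Therefore
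\begin{equation}\label{eq:upperH}
\mu(\h)\le2u\min\{1,4d/\sqrt n\}\le8u\sqrt r\,\beta.
\end{equation}
We claim that
\begin{equation}\label{eq:lowerH}
\mu(\h)\ge(\beta/160)^r.
\end{equation}
Together with (\ref{eq:upperH}), this yields $u\ge\beta^{r-1}/(8\sqrt r\,160^r)\ge(10^{-6}\beta)^{r-1}$, as required.

To prove the claim, put $\tilde f_i(a):=\E_{\mu_a}f_i$, and define a continuous odd map $G:[-1,1]^n\to\R^r$ by
\[
G(a):=\big(\tilde f_1(a)-\tilde f_r(a),\ \ldots,\ \tilde f_{r-1}(a)-\tilde f_r(a),\ S(a)\big).
\]
We will apply Theorem \ref{thm:waist} with $m=r$; note that $r\le d+1<n$.

\medskip
\noindent\emph{Case 1: $d\ge10r$.} Take $F=G$ and $\eta=\beta^2/20$, and let $a\in Z$. The numbers $\tilde f_i(a)$ are all equal. Since $\mu_{-a}(\h)=\mu_a(\h)$, we may replace $a$ by $-a$ if necessary, and assume that they are at most $0$. Each down-set $\{f_i=-1\}$ then has $\mu_a$-measure at least $1/2$, so $\mu_a(\D)\ge2^{-r}$ by Lemma \ref{lem:harris}.

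Next, $S(a)=0$ and
\[
2V(a)+\frac{4d}3\le2r+\frac{d^2}{10r}+\frac{4d}3\le\frac{d^2}{3r}.
\]
So (\ref{eq:bernstein}) gives $\mu_a(|S|>d)\le2e^{-3r}\le2^{-r-1}$. It follows that $\mu_a(\h)\ge\mu_a(\e)\ge2^{-r-1}$. By Theorem \ref{thm:waist},
\[
\mu(\h)\ge(\beta^2/20)^{r/2}\,2^{-r-1}\ge(\beta/160)^r.
\]

\medskip
\noindent\emph{Case 2: $d<10r$.} For $a\in\Omega$, let $\tau(a)$ be the minimum of $1/2$ and the $(r+1)$th smallest of the numbers $|a_1|,\ldots,|a_n|$. The function $\tau$ is continuous, even and positive on $\Omega$. Define $b(a)\in[-1,1]^n$ by
\[
b(a)_j:=\max\{-1,\ \min\{1,\ a_j/\tau(a)\}\}.
\]
Take $F=G\circ b$ and $\eta=r/n$, and let $a\in Z$, so that $V(a)\le2r$. Write $b=b(a)$ and $J=\{j:|a_j|<\tau(a)\}$. Then $|J|\le r$, and the support of $\mu_b$ is the subcube
\[
R:=\{x:\ x_j=\mathrm{sign}(a_j)\text{ for all }j\notin J\}.
\]

We first show that $R$ meets $\h$. Let $x^-$ and $x^+$ be the least and the greatest element of $R$. Since $S(b)=0$, we have $S(x^-)\le0\le S(x^+)$. Also $S(x^+)-S(x^-)=2|J|\le2d+2\le4d$, so $|S|\le4d$ throughout $R$. Let $\alpha$ be the common value of the $\tilde f_i(b)$.
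\begin{itemize}
\item If $\alpha=-1$, then every $f_i$ equals $-1$ on $R$, so $x^+\in\e$.
\item If $\alpha=1$, then every $f_i$ equals $1$ on $R$, so $-x^-\in\e$.
\item If $|\alpha|<1$, then no $f_i$ is constant on $R$. Hence $f_i(x^-)=-1$ and $f_i(x^+)=1$ for all $i$, so both $x^-$ and $-x^+$ lie in $\D$. As $S(x^-)+S(-x^+)\ge-2d-2$, one of these two points has $S\ge-d-1$. By parity it has $S\ge-d$, so it lies in $\e$.
\end{itemize}
In each case there is a point $x\in R\cap\h$. We have $|a_j|<1/2$ for $j\in J$, and $(1+t)/2\ge2^{t-1}\ge2^{t^2-1}$ for $t\in[0,1]$. Therefore
\[
\mu_a(\h)\ge\mu_a(x)\ge4^{-|J|}\prod_{j\notin J}\frac{1+|a_j|}2\ge4^{-r}2^{-V(a)}\ge16^{-r}.
\]
Theorem \ref{thm:waist} now gives $\mu(\h)\ge(r/n)^{r/2}16^{-r}$. Since $\beta\le d/\sqrt{rn}\le10\sqrt{r/n}$, this proves (\ref{eq:lowerH}).
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}.]
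We may assume that $d\le\sqrt{rn}$. Partition $[n]$ into $r$ blocks $X_i$, each of size at least $\lfloor n/r\rfloor\ge n/(2r)$, and take the intersecting families (\ref{eq:majority}). If $A$ lies in none of them, then the integers $t_i:=\lfloor|X_i|/2\rfloor-|A\cap X_i|$ are nonnegative. Their sum does not depend on $A$, and is at most $d/2$. Since $r-1\le d$, the number of possible vectors $(t_1,\ldots,t_r)$ is at most
\[
\binom{\lfloor d/2\rfloor+r-1}{r-1}\le\Big(\frac{3ed}{2(r-1)}\Big)^{r-1}\le\Big(\frac{3ed}r\Big)^{r-1}.
\]
Each vector arises from at most $\prod_i2^{|X_i|}/\sqrt{|X_i|}\le2^n(2r/n)^{r/2}$ sets $A$. By (\ref{eq:binom}), $\binom nk\ge2^{n-r}/\sqrt{2n}$. Hence
\[
u(n,k,r)\le2^{r+1}\sqrt r\,\big(3\sqrt2\,e\beta\big)^{r-1}\le12^{r-1}(12\beta)^{r-1}\leq(150\beta)^{r-1}.\qedhere
\]
\end{proof}

\subsection*{Upper shadows of two nearly complementary families}
A family of density about $1/2$ near the middle layer can have $\Delta(\A)=O(1/n)$, as a star shows. Theorem \ref{thm:two} will follow from the fact that a family and its complement cannot both grow so slowly.

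In this subsection, $n\to\infty$ and $\ell=(1/2+o(1))n$. Expectations and norms refer to a uniformly random $x\in\binom{[n]}{\ell}$.

\begin{prop}\label{prop:shadows}
Let $\A,\B\subset\binom{[n]}{\ell}$ have densities $1/2+o(1)$, and suppose that $\sigma(\A\cap\B)=o(1)$. Then
\[
\Delta(\A)+\Delta(\B)\ge(2-o(1))\sqrt{\frac2{\pi n}}.
\]
\end{prop}

We need two lemmas. For $\A\subset\binom{[n]}{\ell}$, write $c_j=c_j(\A):=\Cov(1_\A,x_j)$, and note that $\sum_jc_j=0$.

\begin{lem}\label{lem:growth}
Let $\A\subset\binom{[n]}{\ell}$.
\begin{enumerate}
\item[(i)] For every $j$, we have $c_j\ge-2\Delta(\A)$.
\item[(ii)] If $J\subset[n]$ and $|J|=\Theta(n)$, then $\Delta(\A)\ge-\frac2{|J|}\sum_{j\in J}c_j-o(n^{-1/2})$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), let $\alpha$ be the density of $\A$ among the $\ell$-sets that avoid $j$. The density of $\partial^+\A$ is at least $\alpha$ among the $(\ell+1)$-sets containing $j$. By the local LYM inequality, the same is true among those avoiding $j$. So $\Delta(\A)\ge\alpha-\sigma(\A)$. Since $c_j=-2\Pr[x_j=-1](\alpha-\sigma(\A))$ and $\Delta(\A)\geq 0$, this proves (i).

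For (ii), let $L=|J|$, and write $t=|A\cap J|$ for $A\in\binom{[n]}{\ell}$. Let each $A\in\A$ send weight $1/(t+1)$ to each of the sets $A\cup\{j\}$ with $j\in J\setminus A$. No set receives total weight more than $1$, so
\[
\sigma(\partial^+\A)\ge\E[1_\A\,\rho(t)],\qquad\text{where }\rho(t):=\frac{\ell+1}{n-\ell}\cdot\frac{L-t}{t+1}.
\]
The function $\rho$ is convex, so it lies above its tangent at $\bar t:=\E t=\ell L/n$. We have $\rho(\bar t)=1+O(1/n)$ and $\rho'(\bar t)=-(4+o(1))/L$. Since $\E[1_\A(t-\bar t)]=\frac12\sum_{j\in J}c_j$, and this quantity is $O(\sqrt n)$, the claim follows.
\end{proof}

For $J\subset[n]$, let $\E_J$ be the operator that averages a function on $\binom{[n]}{\ell}$ over all permutations of the coordinates in $J$. This is the conditional expectation given the coordinates outside $J$.

\begin{lem}\label{lem:variance}
Let $\A\subset\binom{[n]}{\ell}$ be left-compressed, and let $h=1_\A$. Then $c_1\ge\ldots\ge c_n$. If $J=\{p,p+1,\ldots,q\}$ has size $L\to\infty$, then
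\[
\|h-\E_Jh\|_2^2\le4\sqrt L\,(c_p-c_q)+o(1).
\]
\end{lem}
\begin{proof}
For $i<j$, let $h^{ij}$ be obtained from $h$ by swapping coordinates $i$ and $j$. As $\A$ is left-compressed, $(h-h^{ij})(x_i-x_j)=2|h-h^{ij}|$. Hence
\begin{equation}\label{eq:swap}
c_i-c_j=\E[h(x_i-x_j)]=\|h-h^{ij}\|_1\ge0,
\end{equation}
which proves the first assertion.

Put $I_L=J$ and $L_0=\lceil\sqrt L\rceil$. For $L\ge i>L_0$, obtain $I_{i-1}$ from $I_i$ by removing its $\lceil i/2\rceil$th smallest element. All of these sets contain $p$ and $q$. By orthogonality,
\begin{equation}\label{eq:martingale}
\|h-\E_Jh\|_2^2=\|h-\E_{I_{L_0}}h\|_2^2+\sum_{i=L_0+1}^L\|\E_{I_{i-1}}h-\E_{I_i}h\|_2^2.
\end{equation}
The first term is half the average of $\|h-h\circ\pi\|_1$ over the permutations $\pi$ of $I_{L_0}$. Each $\pi$ is a product of at most $L_0$ transpositions, so by (\ref{eq:swap}) this term is at most $\frac12L_0(c_p-c_q)$.

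Now fix $i>L_0$, and let $j$ be the element removed from $I_i$. Condition on the coordinates outside $I_i$, and let $c'_g$ be the conditional covariance of $h$ and $x_g$, for $g\in I_i$. As in (\ref{eq:swap}), these numbers are non-increasing in $g$, and $\E[c'_p-c'_q]=c_p-c_q$. They sum to zero, so
\[
|c'_j|\le c'_p-c'_q.
\]
Moreover, there is a set $I\subset I_i$ with $|I|\ge i/2$ on which all the $c'_g$ have the same sign and satisfy $|c'_g|\ge|c'_j|$. The conditional variance of $\sum_{g\in I}x_g$ is at most $i$, and that of $h$ is at most $1/4$. So the Cauchy--Schwarz inequality gives
\[
|c'_j|\le1/\sqrt i.
\]
Suppose that between a quarter and three quarters of the coordinates in $I_i$ equal $1$. Then $x_j$ has conditional variance $v\ge3/4$, and the conditional mean of $(\E_{I_{i-1}}h-\E_{I_i}h)^2$ is
\[
\frac{(c'_j)^2}v\le\frac4{3\sqrt i}(c'_p-c'_q).
\]
By the Chernoff bound for the hypergeometric distribution, our supposition fails with probability $e^{-\Omega(i)}$. Hence the sum in (\ref{eq:martingale}) is at most $\frac83\sqrt L\,(c_p-c_q)+o(1)$, and the lemma follows.
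\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shadows}.]
By passing to a subsequence, we may assume that $\sqrt n(\Delta(\A)+\Delta(\B))$ is at most $2$ and converges to a limit $\lambda$. We must show that $\lambda\ge2\sqrt{2/\pi}$.

For $i<j$, apply $C_{ij}$ to $\A$ and $C_{ji}$ to $\B$. This does not increase $|\A\cap\B|$, as one sees by considering each pair of sets interchanged by swapping $i$ and $j$. It does not increase either upper shadow. Repeating this, we may assume that $\A$ is left-compressed and $\B$ is right-compressed. Let $h=1_\A$ and $h'=1_\B$. The hypotheses imply that
\begin{equation}\label{eq:complement}
\|h+h'-1\|_2=o(1).
\end{equation}

Fix an even integer $M\ge4$, and split $[n]$ into consecutive intervals $J_1,\ldots,J_M$ of sizes $n/M+O(1)$. By Lemma \ref{lem:growth}(i), $c_j(\A)\ge-4/\sqrt n$ for all $j$. As the $c_j(\A)$ are non-increasing and sum to zero, we also have $c_j(\A)\le8/\sqrt n$ for $j\ge n/3$. So Lemma \ref{lem:variance} gives
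\[
\sum_{i>M/2}\|h-\E_{J_i}h\|_2^2\le48/\sqrt M+o(1).
\]
By symmetry, the same bound holds for $h'$ and the sum over $i\le M/2$. By (\ref{eq:complement}), it holds for $h$ and that sum too. Let $\bar h:=\E_{J_1}\cdots\E_{J_M}h$. Since the $\E_{J_i}$ are commuting orthogonal projections,
\begin{equation}\label{eq:boolean}
\E[\bar h(1-\bar h)]=\|h-\bar h\|_2^2\le\sum_{i=1}^M\|h-\E_{J_i}h\|_2^2\le96/\sqrt M+o(1).
\end{equation}

Define $W=(W_1,\ldots,W_{M-1})$ by
\[
W_i(x):=n^{-1/2}\sum_{j\in J_1\cup\ldots\cup J_i}(x_j-\E x_j).
\]
Then $\bar h=\E[h\mid W]$. We claim that $W(x)\le W(x')$ (coordinatewise) implies $\bar h(x)\le\bar h(x')$. Indeed, suppose that $W(x)\ne W(x')$. Let $J_i$ be the first block in which $x$ has fewer elements than $x'$, and let $J_{i'}$ be the first block in which it has more. Then $i<i'$, and $W_g(x)<W_g(x')$ for $i\le g<i'$. Take a uniformly random set with the same block counts as $x$, and move a random one of its elements in $J_{i'}$ to a random vacant position in $J_i$. The result is uniform among the sets with the new block counts, and the move never takes a member of $\A$ outside $\A$. So $\bar h$ does not decrease, and we still have $W\le W(x')$. Iterating proves the claim.

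Consequently, $\bar h=\phi_n(W)$ for an increasing function $\phi_n:\R^{M-1}\to[0,1]$, namely $\phi_n(y)=\max(\{0\}\cup\{\bar h(x):W(x)\le y\})$. By Helly's selection argument, there is an increasing function $\phi$ such that, along a subsequence, $\phi_n(y_n)\to\phi(y)$ whenever $y_n\to y$ and $\phi$ is continuous at $y$. An increasing function is continuous almost everywhere. By the central limit theorem for the multivariate hypergeometric distribution, $W$ converges in law to the vector $Y$ of Lemma \ref{lem:gauss}. Hence $(\bar h,W)$ converges in law to $(\phi(Y),Y)$. In particular, $\E\phi(Y)=1/2$, and (\ref{eq:boolean}) gives
\[
\Var\,\phi(Y)\ge1/4-96/\sqrt M.
\]

Finally, apply Lemma \ref{lem:growth}(ii) to $\A$ with $J=J_M$, and to $\B$ with $J=J_1$. Using (\ref{eq:complement}), we obtain
\begin{align*}
\sqrt n\,\Delta(\A)&\ge2M\,\E[hW_{M-1}]-o(1),\\
\sqrt n\,\Delta(\B)&\ge-2M\,\E[h'W_1]-o(1)=2M\,\E[hW_1]-o(1).
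\end{align*}
We may replace $h$ by $\bar h$ in these expectations. The second moments of $W$ are bounded, so we may also pass to the limit. By Lemma \ref{lem:gauss},
\[
\lambda\ge2M\,\E[\phi(Y)(Y_1+Y_{M-1})]\ge2\sqrt{32/\pi}\,\big(1/4-96/\sqrt M\big).
\]
Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}.]
For the upper bound, take disjoint sets $X_1,X_2$ of odd sizes $n/2+O(1)$ that cover all but at most one point of $[n]$, and use the families (\ref{eq:majority}). If $n$ is even, there are at most $d/2$ possible pairs $(|A\cap X_1|,|A\cap X_2|)$ for a missed set $A$. Each pair accounts for at most $(1+o(1))2^n\cdot4/(\pi n)$ sets. If $n$ is odd, there are at most $d$ possible pairs, and each accounts for at most $(1+o(1))2^{n-1}\cdot4/(\pi n)$ sets. Dividing by $\binom nk=(1+o(1))2^n\sqrt{2/(\pi n)}$ gives the upper bound.

For the lower bound, let $\f_1,\f_2$ be optimal, and write $u=u(n,k,2)$, which is $o(1)$ by the above. For $k\le\ell\le n-k$, let $\f_i^\ell$ be the family of $\ell$-sets that contain a member of $\f_i$, and let $\alpha_i(\ell)$ be its density. The complement of a member of $\f_i$ does not lie in $\f_i^{n-k}$. Hence
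\[
\alpha_i(k)+\alpha_i(n-k)\le1\quad(i=1,2),\qquad\text{while}\qquad\alpha_1(k)+\alpha_2(k)\ge1-u.
\]
As $\alpha_i$ is non-decreasing, it follows that $|\alpha_i(\ell)-1/2|\le u$ for all $\ell$. By the local LYM inequality, $\f_1^\ell\cup\f_2^\ell$ has density at least $1-u$, so $\f_1^\ell\cap\f_2^\ell$ has density at most $3u$. Furthermore,
\[
\sum_{\ell=k}^{n-k-1}\big(\Delta(\f_1^\ell)+\Delta(\f_2^\ell)\big)=\sum_{i=1}^2\big(\alpha_i(n-k)-\alpha_i(k)\big)\le2u.
\]
The sum on the left has $d$ terms. Applying Proposition \ref{prop:shadows} to the smallest of them gives $2u/d\ge(2-o(1))\sqrt{2/(\pi n)}$.
\end{proof}

\subsection*{Interlacing pairs}
Two sets $\{b_1<\ldots<b_t\}$ and $\{b_1'<\ldots<b_t'\}$ \emph{interlace} if, possibly after exchanging them, $b_1<b_1'<b_2<\ldots<b_t<b_t'$. The next lemma uses the moment curve, as in Schrijver's proof \cite{schrijver}, but keeps one dimension to spare. This allows us to control both sets of a pair.

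\begin{lem}\label{lem:interlace}
Let $k\ge2$, $n\geq 2k$ and $r=n-2k+1$. Let $\f_1,\ldots,\f_r\subset\binom{[n]}{k}$ be intersecting, and let $\U$ be the family of $k$-sets that lie in none of them. Then $\partial^-\U$ contains two interlacing sets.
\end{lem}
\begin{proof}
Let $\Sigma$ be the unit sphere of the subspace
\[
\Big\{y\in\R^n:\ \sum_jy_jj^t=0\text{ for }0\le t\le2k-4\Big\}.
\]
This subspace has dimension $r+2$, so $\Sigma$ is a copy of $S^{r+1}$. For $y\in\Sigma$, let $A(y):=\{j:y_j>0\}$. Every $y\in\Sigma$ has at least $2k-3$ sign changes, since otherwise some polynomial of degree at most $2k-4$ would have the same sign as $y$ on the support of $y$. Hence $A(y)$ and $A(-y)$ contain interlacing $(k-1)$-sets. Only finitely many $y\in\Sigma$ have $|A(y)|=|A(-y)|=k-1$, because a support of size $2k-2$ determines $y$ up to sign.

Put
\[
g_i(y):=\sum_{A\in\f_i}\prod_{j\in A}\max\{y_j,0\}.
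\]
Let $K\subset\Sigma$ be the zero set of the odd map $y\mapsto(g_i(y)-g_i(-y))_{i\in[r]}$. As $\f_i$ is intersecting, $g_i(y)$ and $g_i(-y)$ are never both positive. So for $y\in K$, all $k$-subsets of $A(y)$ lie in $\U$. There is no continuous odd map $K\to\{-1,1\}$. Otherwise we could extend it to a continuous odd function on $\Sigma$, and obtain an odd map $S^{r+1}\to\R^{r+1}$ without zeros, contrary to Theorem \ref{thm:borsuk}.

Let $K^+$ be the closure of $\{y\in K:|A(y)|\ge k\}$. The closed sets $K^+$ and $-K^+$ cover all but finitely many points of $K$. If they were disjoint, there would be a continuous odd map $K\to\{-1,1\}$. So there is a point $y\in K^+\cap(-K^+)$. Choose interlacing $(k-1)$-sets $B\subset A(y)$ and $B'\subset A(-y)$. There are points $z\in K$ arbitrarily close to $y$ with $|A(z)|\ge k$, and those close enough have $B\subset A(z)$. Hence $B\in\partial^-\U$. The same argument applied to $-y$ shows that $B'\in\partial^-\U$.
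\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}.]
By adding empty families, we may assume that there are exactly $n-2k+1$ families. Let $\U$ consist of the sets that they miss. As in \cite{kk}, we relabel $[n]$ by a uniformly random permutation. A given ordered pair $(B,B')$ of disjoint $(k-1)$-sets interlaces, with $\min B<\min B'$, with probability $1/\binom{2k-2}{k-1}$. By Lemma \ref{lem:interlace}, some ordered pair from $\partial^-\U$ always does so. Therefore
\[
(k|\U|)^2\ge|\partial^-\U|^2\ge\binom{2k-2}{k-1}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ahk} A. Akopyan, A. Hubard and R. Karasev, Lower and upper bounds for the waists of different spaces, arXiv:1612.06926.

\bibitem{bollobas} B. Bollob\'as, \emph{Combinatorics}, Cambridge University Press, 1986.

\bibitem{blm} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

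\bibitem{deimling} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem{el} D. Ellis and N. Lifshitz, On the union of intersecting families, \emph{Combin. Probab. Comput.} 28 (2019), 826--839.

\bibitem{erdos} P. Erd\H{o}s, Problems and results in combinatorial analysis, in \emph{Colloquio Internazionale sulle Teorie Combinatorie (Roma, 1973), Tomo II}, Accad. Naz. Lincei, 1976, 3--17.

\bibitem{EKR} P. Erd\H{o}s, C. Ko and R. Rado, Intersection theorems for systems of finite sets, \emph{Quart. J. Math. Oxford} 12 (1961), 313--320.

\bibitem{ff} P. Frankl and Z. F\"uredi, Extremal problems concerning Kneser graphs, \emph{J. Combin. Theory Ser. B} 40 (1986), 270--284.

\bibitem{gromov} M. Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003), 178--215.

\bibitem{harris} T. E. Harris, A lower bound for the critical probability in a certain percolation process, \emph{Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

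\bibitem{ik} E. Inozemtsev and A. Kupavskii, Two questions on Kneser colorings, arXiv:2405.08797.

\bibitem{kk} S. Kiselev and A. Kupavskii, Sharp bounds for the chromatic number of random Kneser graphs, arXiv:1810.01161.

\bibitem{klartag} B. Klartag, Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets, arXiv:1702.02315.

\bibitem{kleitman} D. J. Kleitman, Families of non-disjoint subsets, \emph{J. Combin. Theory} 1 (1966), 153--155.

\bibitem{lovasz} L. Lov\'asz, Kneser's conjecture, chromatic number, and homotopy, \emph{J. Combin. Theory Ser. A} 25 (1978), 319--324.

\bibitem{matousek} J. Matou\v{s}ek, A combinatorial proof of Kneser's conjecture, \emph{Combinatorica} 24 (2004), 163--170.

\bibitem{milnor} J. Milnor, \emph{Morse Theory}, Annals of Mathematics Studies 51, Princeton University Press, 1963.

\bibitem{pisier} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Probability and Analysis (Varenna, 1985)}, Lecture Notes in Math. 1206, Springer, 1986, 167--241.

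\bibitem{schrijver} A. Schrijver, Vertex-critical subgraphs of Kneser graphs, \emph{Nieuw Arch. Wisk.} (3) 26 (1978), 454--461.

\end{thebibliography}

\end{document}
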